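\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{I.\arabic{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dT}{\dot T^*X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Elastic waves in polyhedral media]
{Propagation and diffraction of singularities for elastic and transmission
problems in polyhedral media}
\author{Claude}
\date{Autonomous unpublished manuscript}

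\begin{abstract}
For isotropic elastic or acoustic waves in a body made of homogeneous
polyhedral pieces, in two or three dimensions, singularities are shown to
follow broken rays through all faces, edges and vertices. Outside a closed
null set of directions each edge and vertex has a smooth diffraction
coefficient, and the diffracted wave is conormal and smoother than the direct
wave by the amount predicted by Keller.
\end{abstract}
\maketitle

\section*{Introduction}

An elastic wave is diffracted when it meets an edge or a vertex of a body, or
a junction of several materials. It may also change type there, or leave as a
wave guided by a face or an edge. This paper determines where the resulting
singularities can go, and how strong the diffracted ones are, when the body
consists of finitely many homogeneous isotropic polyhedral pieces. We first
show that singularities follow broken rays. We then show that, in almost every
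pair of directions, the wave diffracted by a corner has the form postulated in
Keller's geometrical theory of diffraction \cite{Ke}. The results cover, for
instance, the vertex of an elastic cube with free faces, the vertex of a
penetrable polyhedron, and any junction of elastic wedges.

For a scalar wave with a single speed the subject is well developed. After
Sommerfeld \cite{So} and Cheeger and Taylor \cite{CT}, Melrose and Wunsch
\cite{MW} proved two theorems on conic manifolds. The diffractive theorem
locates the singularities. The geometric theorem shows that the fundamental
solution is weaker on the rays which are not limits of rays missing the cone
point. On manifolds with corners the first theorem is due to Lebeau \cite{Le}
in the analytic category and to Vasy \cite{Va2} in the smooth category (see
\cite{Va3} for differential forms). The second was extended to edges and
corners by Melrose, Vasy and Wunsch \cite{MVW1,MVW2}.

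Much less is known when there are several speeds. Smooth boundaries and
interfaces are treated in \cite{Ta1,Ta2,SUV}. Croisille and Lebeau \cite{CL},
Kamotski and Lebeau \cite{KL}, and Babich and Mokeeva \cite{BM} analyzed a
single planar wedge (immersed, stress-free and transparent, respectively)
through integral equations for spectral functions on its two faces. Katsnelson
\cite{Ka} proved diffractive and geometric theorems for elasticity on manifolds
with edge singularities, where no face or interface runs into the edge. As far
as we know, neither theorem has been available at a three-dimensional vertex of
an elastic or penetrable polyhedron, or at a general junction of materials. One
obstacle is that the Laplacian of the cross section, which nearly commutes with
the wave operator in \cite{MW}, has no analogue in these problems.

Let $X$ be such a body, stratified by its cells, faces, edges and vertices. A
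\emph{ray} is a polygonal path which obeys Snell's law at each break. In a cell
it moves at the pressure or the shear speed. It may also run along a face or an
edge at one of a discrete family of speeds, namely those of head waves and of
guided waves (Rayleigh, Stoneley and wedge waves).

\begin{itheorem}[Diffractive theorem]\label{I1}
The wavefront set of a solution, measured tangentially to the strata, is a
union of maximally extended rays.
\end{itheorem}

Now fix an edge or vertex $F$, of codimension $d$. An incoming and an outgoing
direction with the same slowness along $F$ are always joined by a ray having a
single break, on $F$. We call the pair \emph{geometric} if some other ray in
the tangent cone at $F$ also joins them. This happens on shadow and reflection
boundaries and in the directions of head waves.

\begin{itheorem}[Geometric theorem]\label{I2}
The geometric pairs form a closed set of measure zero, and outside it the
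diffraction coefficient of $F$ is smooth. Along a singly diffracted ray with
non-geometric directions the propagator is, microlocally, a classical conormal
distribution which is $(d-1)/2$ derivatives smoother than the direct wave.
\end{itheorem}

The gain is thus half a derivative at an edge and one derivative at a vertex in
$\RR^3$. Sommerfeld's wedge shows that it cannot be increased in general. We do
not compute the coefficient, and we do not treat curved faces, variable
coefficients or anisotropic materials. Precise statements are in
\S\ref{s:statement}.

The proofs use the idea of \cite{MW} that passage through a corner is governed
by the radial vector field $x\cdot D_x+tD_t$ together with a fixed-frequency
scattering problem on the model cone. We apply it at every point of every
stratum. Conservation of the radial field fixes the time at which a singularity
arrives. The model problem shows that no singularity moves along a stratum
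faster than its phase velocity, and that it moves strictly more slowly except
at the special speeds. Together these facts force the singularity to come from
an incoming ray. The argument uses no Lopatinski condition and no parametrix.
Scaling then replaces the missing tangential Laplacian: a high angular
frequency at the corner rescales to a ray at unit distance from it, to which
Theorem~\ref{I1} applies.

Several tools come from many-body scattering. The induction in
\S\ref{s:normal} is modeled on the proofs of the Mourre estimate in
\cite{PSS,FH}, and Lemma~\ref{l:SS} is a form of the velocity estimate in
\cite{HSS}. Rays with bound-state segments, and bounds on their number of
breaks, appear in \cite{Va1}. Reading the singularities of a scattering matrix
from rays is familiar from \cite{MZ,Va1}.

In \S\ref{s:media} and \S\ref{s:WF} we describe the medium and the wavefront
set, and in \S\ref{s:statement} we state the theorems. The model problem is
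analyzed in \S\ref{s:normal} and the rays in \S\ref{s:flow}. The basic
propagation step is proved in \S\ref{s:radial} and the diffractive theorem in
\S\ref{s:diff}. Sections \ref{s:S} and \ref{s:conormal} contain the proof of
the geometric theorem.

\section{Polyhedral media and their tangent models}\label{s:media}

Let $n=2$ or $3$, and let $X\subset\RR^n$ be the closure of an open set. We
assume that $X$ is partitioned into finitely many \emph{strata}. Each stratum
$F$ is a connected open subset of an affine subspace, with direction space
$T_F$, and is a finite union of relatively open convex polyhedra. Near each
$p\in F$ the partition is invariant under translations in $T_F$ and dilations
about $p$. We write $F<F'$ if $F\subset\overline{F'}\setminus F'$, and $\pi_F$
for the orthogonal projection onto $T_F$.

The strata of dimension $n$ and $n-1$ are the \emph{cells} and the
\emph{faces}. A face with cells on both sides is an \emph{interface}. Every
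other face is declared to be either free or clamped. In each cell we are given
constants $\rho>0$, $\mu>0$ and $\lambda$, with $n\lambda+2\mu>0$.

Let $V$ be the space of $\CC^n$-valued functions which are $H^1$ in each cell,
have equal traces on the two sides of each interface, and vanish on the clamped
faces. Put
\[
Q(u)=\int_Xq(\nabla u)\,dx,\qquad
q(M)=\lambda|\operatorname{tr}M|^2+\tfrac{\mu}{2}|M+M^T|^2 .
\]
The \emph{speeds} of a cell are $\sqrt{(\lambda+2\mu)/\rho}$ and
$\sqrt{\mu/\rho}$. In the acoustic problem $u$ is scalar, $q(M)=\mu|M|^2$, and
each cell has the one speed $\sqrt{\mu/\rho}$. We treat both problems together.
All $L^2$ norms are taken with respect to $\rho\,dx$.

Korn's inequality $\|\nabla u\|\le C(\|\nabla u+\nabla u^T\|+\|u\|)$ holds on
each convex polyhedron \cite{Ni}, so $Q$ is closed. Let $L$ be the associated
self-adjoint operator, and set
\[
P=\sqrt L,\qquad U(t)=e^{-itP}.
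\]
If $c_+$ is the largest speed of a cell, then
\begin{equation}\label{e:speed}
q(u\otimes\xi)\le c_+^2\rho|\xi|^2|u|^2 .
\end{equation}
By the usual energy argument, $\cos sP$ enlarges supports by at most $c_+|s|$
and is determined by the medium within that distance of the support.

Place the origin at $p\in F$ and write $x=(z,w)\in T_F\times T_F^\perp$. Near
$p$ the medium coincides with its \emph{tangent model} $X_F=T_F\times C_F$,
where $C_F$ is a cone. This is again a polyhedral medium, and a subscript $F$
will denote the objects attached to it. It is invariant under dilations, under
translations in $T_F$ and, by isotropy, under $O(T_F)$ acting on both points
and components. Scaling removes the lower order term from Korn's inequality, so
for some $c_->0$ and all $F$
\begin{equation}\label{e:Korn}
c_-^2\|\nabla u\|^2\le Q_F(u).
\end{equation}

The Fourier transform in $z$ decomposes $Q_F$ into forms $Q_\zeta$,
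$\zeta\in T_F$, on $L^2(C_F)$. They are quadratic polynomials in $\zeta$ and
have a common domain, which we again call $V$. The corresponding operators
$L_F(\zeta)$ are the \emph{reduced normal operators}. For $\zeta\ne0$ the
symmetries show that $L_F(\zeta)$ is unitarily equivalent to $|\zeta|^2L_F(e)$,
where $e$ is any unit vector of $T_F$.

\begin{definition}
Let $\cE_F$ be the set of $c>0$ such that $c^2$ is an eigenvalue of $L_F(e)$;
it is empty if $F$ is a vertex. The set of \emph{admissible speeds} on $F$ is
$\cC_F=\bigcup_{F'\ge F}\cE_{F'}$.
\end{definition}

For a cell these are just its speeds. Each $\cC_F$ is countable, since
$L^2(C_F)$ is separable.

\section{Tangential wavefront set}\label{s:WF}

We consider families $u=(u_h)$ in $L^2$, where $h$ runs over a subset of
$(0,1)$ accumulating at $0$ and $\|u_h\|=O(h^{-N})$ for some $N$. A family is
\emph{negligible} if it is $O(h^\infty)$, and $\equiv$ denotes equality modulo
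negligible families. We call $u$ \emph{monochromatic} if $u\equiv\Psi u$, where
\[
\Psi=\psi\big(h^{-1/2}(hP-1)\big)\quad\text{for some }\psi\in C_c^\infty(\RR).
\]

The compressed phase space $\dT$ consists of the pairs $(x,\zeta)$ with $x$ in
a stratum $F$ and $\zeta\in T_F$. A basis of neighborhoods of this point is
given by the sets $\{(x',\zeta'):|x'-x|<\ep,\ |\pi_F\zeta'-\zeta|<\ep\}$.

A \emph{test operator} at $(x,\zeta)$ is $B=a(hD_z)\chi$. Here $a$ and $\chi$
are smooth compactly supported cutoffs with values in $[0,1]$, equal to $1$
near $\zeta$ and $x$ respectively, and $X$ coincides with $X_F$ near
$\supp\chi$. The \emph{microsupport} of $B$ is
$\{(x',\zeta'):x'\in\supp\chi,\ \pi_F\zeta'\in\supp a\}$. We say that
$(x,\zeta)\notin\WF(u)$ if $Bu$ is negligible for some test operator $B$ at
$(x,\zeta)$.

For $m\in C_c^\infty(0,\infty)$ we have
\begin{equation}\label{e:cos}
m(P)=\frac1\pi\int\hat m(s)\cos(sP)\,ds .
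\end{equation}
Suppose that $t$ is small, that $\chi$ is supported near $p\in F$, and that
$\chi_1=1$ near the closed $c_+|t|$-neighborhood of $\supp\chi$. Then
\eqref{e:cos} and finite propagation speed give
\begin{equation}\label{e:local}
\chi U(t)\Psi\equiv\chi U_F(t)\Psi_F\chi_1,\qquad
U(t)\Psi\chi\equiv\chi_1U_F(t)\Psi_F\chi .
\end{equation}
The operator $U_F(t)\Psi_F$ commutes with $D_z$.

\begin{lemma}\label{l:WF}
Let $u$ and $v$ be monochromatic.
\begin{enumerate}
\item[(i)] $\WF(u)$ is a closed subset of $\{|\zeta|\le1/c_-\}$. If it misses
the microsupport of a test operator $B$, then $Bu$ is negligible.
\item[(ii)] If $v$ is negligible outside a compact set and
$\WF(u)\cap\WF(v)=\emptyset$, then $\langle u,v\rangle$ is negligible.
\item[(iii)] For any family $f$, the family $\Psi B^*f$ is monochromatic, is
negligible away from $\supp\chi$, and has its wavefront set in the microsupport
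of $B$.
\item[(iv)] Let $t$ be small, let $x$ be near $p\in F$, and let
$(x,\eta)\in\WF(U(t)u)$. Then there is $(x',\eta')\in\WF(u)$ with
$|x'-x|\le c_+|t|$ and $\pi_F\eta'=\pi_F\eta$. In particular
\[
\WF[u]:=\{(t,x,\eta):(x,\eta)\in\WF(U(t)u)\}
\]
is closed in $\RR\times\dT$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:Korn} and \eqref{e:local}, the part of $\chi u$ with tangential
frequency outside a neighborhood of the ball $|\zeta|\le1/c_-$ is negligible.
A test operator for $F$ is also a semiclassical pseudodifferential operator in
the variables tangent to any $F'>F$, so the usual calculus applies to it near
every point of its microsupport.

Given an open cover of $\dT$ over a compact set, choose over each point $p$ a
finite partition of unity in $\zeta$ on that ball, and then a finite partition
of unity in $x$. This writes $u$ over the compact set, modulo a negligible
family, as a finite sum of terms $\chi'a(hD_z)\chi u$ subordinate to the cover.
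Statements (i) and (ii) follow. Statements (iii) and (iv) follow from (i) and
\eqref{e:local}, by commuting $a(hD_z)$ through $U_F(t)\Psi_F$.
\end{proof}

A single solution $U(t)f$, with $f$ in the domain of some real power of $1+L$,
gives the monochromatic family $\Psi f$, $0<h<1$, where we take $\psi=1$ near
$0$. Its wavefront set is defined to be $\WF[\Psi f]$. Over a cell this is the
usual wavefront set in space-time, with the time frequency normalized to $-1$.
Up to a term of bounded frequency, every solution of $(\partial_t^2+L)u=0$ is
the sum of one such solution and the complex conjugate of another.

\section{Statement of the theorems}\label{s:statement}

\begin{definition}
A \emph{ray} is a continuous curve $x(t)$ in $X$ which consists of locally
finitely many affine pieces and has the following properties.
\begin{enumerate}
\item Each open piece lies in one stratum $F$, and its velocity $v$ satisfies
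$|v|\in\cC_F$. Its \emph{slowness} is $\xi=v/|v|^2$.
\item At a point of a stratum $F$ where two pieces meet, their slownesses have
the same projection on $T_F$.
\end{enumerate}
We identify the ray with its lift $(x(t),\pi_F\xi(t))\in\dT$, where $F$ is the
stratum containing $x(t)$.
\end{definition}

\begin{theorem}[Propagation]\label{t:prop}
If $u$ is monochromatic, then every point of $\WF[u]$ lies on a ray which is
defined for all $t\in\RR$ and whose graph is contained in $\WF[u]$.
\end{theorem}

This is the precise form of Theorem~\ref{I1}.

Now let $F$ have codimension $d\ge2$. By finite propagation speed, diffraction
at $F$ may be studied in $X_F$. Choose cells $K'$ and $K$ of $X_F$, a speed
$c'$ of $K'$ and a speed $c$ of $K$. A vector $\xi$ with $|\xi|=1/c$ is
\emph{outgoing} if $(0,\xi_w)\in K$. A vector $\xi'$ with $|\xi'|=1/c'$ is
\emph{incoming} if $(0,-\xi'_w)\in K'$. Let $\cD$ be the manifold of such pairs
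$(\xi,\xi')$ with $\pi_F\xi=\pi_F\xi'$. It has coordinates
\[
\sigma=\pi_F\xi,\qquad\theta=\xi_w/|\xi_w|,\qquad\theta'=\xi'_w/|\xi'_w| .
\]

Put $v=c^2\xi$ and $v'=c'^2\xi'$. A \emph{Keller ray} consists of two
half-lines, $p+(t-t_0)v'$ for $t\le t_0$ and $p+(t-t_0)v$ for $t\ge t_0$, with
$p\in F$. The pair $(\xi,\xi')$ is \emph{geometric} if some ray of $X_F$ which
is not a Keller ray has slowness $\xi'$ in $K'$ for $t\ll0$ and slowness $\xi$
in $K$ for $t\gg0$. Let $\cG\subset\cD$ be the set of geometric pairs.

The \emph{diffraction coefficient} $S(\sigma,\theta,\theta')$ is the kernel of
the scattering matrix between the two channels. It is constructed in
\S\ref{s:S} as a distribution on $\cD$, with values in linear maps between the
polarization spaces.

\begin{theorem}[Diffraction coefficient]\label{t:S}
The set $\cG$ is closed and has measure zero in $\cD$, and $S$ is smooth on
$\cD\setminus\cG$.
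\end{theorem}

Let $x_0'$ and $x_0$ lie on the first and second halves of a Keller ray with
slownesses $(\xi_0,\xi_0')\notin\cG$. Let $\Pi(\eta)$ be the projection onto
the polarizations of speed $c$ in $K$. Set
\[
B=\varphi\,\chi(D)\Pi(D)\,\varphi_1,\qquad
B'=\varphi_1'\,\chi'(D)\Pi'(D)\,\varphi' .
\]
Here $\varphi,\varphi_1\in C_c^\infty(K)$, the function $\varphi$ has small
support and equals $1$ near $x_0$, and $\varphi_1=1$ near $\supp\varphi$. The
symbol $\chi$ is a conic cutoff to a narrow cone about $\xi_0$ which vanishes
near the origin. The primed objects are defined in the same way.

\begin{theorem}[Conormality of the diffracted wave]\label{t:con}
Near $(x_0,x_0')$ the kernel of $BU_F(t)B'$ is, modulo a smooth function,
\[
\int_0^\infty e^{i\tau(T(x,x')-t)}a(x,x',\tau)\,d\tau,\qquad
T(x,x')=\min_{p\in F}\Big(\frac{|x-p|}{c}+\frac{|p-x'|}{c'}\Big),
\]
where $a$ is a classical symbol of order $(n-d)/2$. Its leading coefficient is
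a nonzero scalar multiple of the value of $S$ on the Keller ray from $x'$ to
$x$.
\end{theorem}

The direct wave in a homogeneous medium has the same form, with phase
$\tau(|x-x'|/c-t)$ and a symbol of order $(n-1)/2$. Thus Theorems~\ref{t:S} and
\ref{t:con} give Theorem~\ref{I2}. Suppose further that a covector is reached
from $x_0'$, at a given time, by this Keller ray and by no other ray. Then
Theorem~\ref{t:prop} shows that $B$ and $B'$ may be dropped, and the formula
describes the fundamental solution microlocally at that covector.

\section{Reduced normal operator}\label{s:normal}

Fix $F$ and write $L(\zeta)=L_F(\zeta)$. For $e\in T_F$ consider the quadratic
form
\[
G_\zeta(e;u)=\tfrac12\,e\cdot\partial_\zeta Q_\zeta(u).
\]
At frequency one it measures the group velocity in the direction $e$. By
\eqref{e:speed},
\begin{equation}\label{e:G}
|G_\zeta(e;u)|\le c_+|e|\,Q_\zeta(u)^{1/2}\|u\| .
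\end{equation}

A \emph{Weyl sequence at $\zeta$} is a sequence $u_j\in V$ with $\|u_j\|=1$ and
$(L(\zeta)-1)u_j\to0$ in $V^*$. Such a sequence is bounded in $V$, and the
definition is unchanged if $L(\zeta)$ is replaced by $L(\zeta_j)$ with
$\zeta_j\to\zeta$. Let $\kappa_F(\zeta)$ be the supremum of $0$ and of the
numbers $\limsup G_\zeta(\zeta;u_j)$, taken over all Weyl sequences at $\zeta$.
A diagonal argument shows that $\kappa_F$ is upper semicontinuous. Note that
$\kappa_F(0)=0$.

\begin{lemma}\label{l:sym}
\textup{(i)} If $L(\zeta)u=Eu$, then $G_\zeta(\zeta;u)=E\|u\|^2$.

\textup{(ii)} If $\zeta\ne0$ and $e\perp\zeta$, then $G_\zeta(e;u_j)\to0$ for
every Weyl sequence at $\zeta$.
\end{lemma}

\begin{proof}
The dilate $u_s(w)=u(e^sw)$ is an eigenfunction of $L(e^s\zeta)$ with
eigenvalue $e^{2s}E$. Hence
\[
(Q_{e^s\zeta}-Q_\zeta)(u_s,u)=(e^{2s}-1)E\langle u_s,u\rangle .
\]
Dividing by $s$, and using $u_s\to u$ in $V$, gives (i).

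For (ii), choose a skew map $J$ of $T_F$ with $J\zeta=e$. Let it act on the
components of $u$, and by zero in the acoustic case. Differentiating
$Q_{g\zeta}(gu)=Q_\zeta(u)$ along $g=e^{sJ}$ gives
\[
G_\zeta(e;u)=-\operatorname{Re}Q_\zeta(u,Ju)
=-\operatorname{Re}\langle(L(\zeta)-1)u,Ju\rangle ,
\]
and $J$ is bounded on $V$.
\end{proof}

\begin{proposition}\label{p:Mourre}
For every stratum $\kappa_F\le1$, and $\kappa_F(\zeta)=1$ only if
$|\zeta|^{-1}\in\cC_F$. The set $\cC_F$ is a closed subset of $[c_-,c_+]$, and
it is finite if $F$ is a cell or a face.
\end{proposition}

\begin{proof}
The inclusion $\cE_F\subset[c_-,c_+]$ follows from \eqref{e:Korn}, \eqref{e:G}
and Lemma~\ref{l:sym}(i). For a cell, $V$ is finite dimensional and the
remaining statements follow from Lemma~\ref{l:sym}(i). We assume them for all
$F'>F$. For $\zeta\neq0$ put
\[
\kappa^*=\max_{F'>F}\ \sup\Big\{\frac{|\zeta|^2}{|\eta|^2}\,\kappa_{F'}(\eta):
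\eta\in T_{F'},\ \pi_F\eta=\zeta\Big\}.
\]
The supremum is attained, by upper semicontinuity and decay at infinity. So
$\kappa^*\le1$, with equality only if $|\zeta|^{-1}\in\cC_{F'}$ for some
$F'>F$.

\emph{Step 1.} Fix $F'>F$ and give its form domain the norms
$\|u\|_\eta^2=Q_\eta(u)+\|u\|^2$, with dual norms $\|\cdot\|_{\eta,*}$. We
claim that for each $\ep>0$ there is $C$ such that
\begin{equation}\label{e:fiber}
G_\eta(\zeta;u)\le(\kappa^*+\ep)\|u\|^2+C\|(L_{F'}(\eta)-1)u\|_{\eta,*}^2
\end{equation}
for all $u$ and all $\eta$ with $\pi_F\eta=\zeta$.

Otherwise there are $\eta_j$ and $u_j$, with $\|u_j\|_{\eta_j}=1$, which
violate \eqref{e:fiber} with $C=j$. The left side is bounded by \eqref{e:G}, so
the dual norms tend to $0$. Therefore $\|u_j\|^2\to1/2$, and $\eta_j$ is
bounded by \eqref{e:Korn}. Along a subsequence $\eta_j\to\eta$, and
$u_j/\|u_j\|$ is a Weyl sequence at $\eta$. Now
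$\zeta=|\zeta|^2|\eta|^{-2}\eta+e$ with $e\perp\eta$. By Lemma~\ref{l:sym}(ii),
\[
\limsup G_\eta(\zeta;u_j)/\|u_j\|^2
\le|\zeta|^2|\eta|^{-2}\kappa_{F'}(\eta)\le\kappa^*,
\]
which is a contradiction.

\emph{Step 2.} Suppose that $v_j\to0$ weakly in $V$ and that
$(L(\zeta)-1)v_j\to0$ in $V^*$. We show that
\begin{equation}\label{e:ess}
\limsup\big(G_\zeta(\zeta;v_j)-\kappa^*\|v_j\|^2\big)\le0 .
\end{equation}
Choose smooth real functions on $C_F$ with $\sum_l\chi_l^2=1$, as follows. The
function $\chi_0$ has compact support. Each of the others is homogeneous of
degree $0$ for large $|w|$, and is supported inside a cone over which $X_F$
coincides with $X_{F'}$ for some $F'>F$. Since $\sum\chi_l\nabla\chi_l=0$,
\[
G_\zeta(\zeta;v_j)=\sum_lG_\zeta(\zeta;\chi_lv_j).
\]
The term with $l=0$ tends to zero by Rellich's theorem and \eqref{e:G}.

Multiplication by $\nabla\chi_l$, which tends to $0$ at infinity, is compact
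from $V$ to $L^2$. Hence $(L(\zeta)-1)\chi_lv_j\to0$ in $V^*$. For $l\ne0$ this
remains true when $\chi_lv_j$ is regarded as a function on the model of $F'$,
as one sees by cutting off the test functions. Take its Fourier transform in
the variables of $T_{F'}\cap T_F^\perp$ and integrate \eqref{e:fiber}. Summing
over $l$ and letting $\ep\to0$ gives \eqref{e:ess}.

\emph{Step 3.} Let $u_j$ be a Weyl sequence at $\zeta$, and pass to a
subsequence with weak limit $u$. Then $L(\zeta)u=u$. Lemma~\ref{l:sym}(i) and
Step 2, applied to $u_j-u$, give
\[
\limsup G_\zeta(\zeta;u_j)\le\|u\|^2+\kappa^*(1-\|u\|^2)\le1 .
\]
If $|\zeta|^{-1}\notin\cC_F$, then $u=0$ and $\kappa^*<1$, so
$\kappa_F(\zeta)<1$.

Suppose next that distinct points of $\cE_F$ converge to $c$. After a fixed
dilation, the corresponding orthonormal eigenfunctions form a weakly null Weyl
sequence at some $\zeta$ with $|\zeta|=1/c$, and $G_\zeta(\zeta;u_j)\to1$. Thus
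$\kappa^*=1$, and $c\in\cC_{F'}$ for some $F'>F$. So $\cC_F$ is closed.

Finally let $F$ be a face, and let $c$ differ from the speeds $c_i$ of the
adjacent cells. The $L^2$ solutions of the equation $L(e)u=c^2u$ on each
half-line are combinations of the exponentials $e^{-\gamma_i|w|}$, where
$\gamma_i=(1-c^2/c_i^2)^{1/2}$ and $c<c_i$. Their polarizations, and the
conditions at $w=0$, are polynomial in the $\gamma_i$. Hence $\cE_F$ is
semialgebraic. Being countable, it is finite.
\end{proof}

\section{Broken ray flow}\label{s:flow}

Consider a ray in $X_F$. The projection $\zeta=\pi_F\xi$ is constant along it.
At a break in a stratum $F'$ both $z$ and $w$ belong to $T_{F'}$, so
$x\cdot\xi$ and $w\cdot\xi$ are continuous. On each piece
\begin{equation}\label{e:mono}
\frac d{dt}(x\cdot\xi)=1,\qquad
\frac d{dt}(w\cdot\xi)=|v|^2|\xi_w|^2\ge0,\qquad
\frac d{dt}|w|^2=2|v|^2\,w\cdot\xi .
\end{equation}
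In what follows pieces are taken to be maximal.

\begin{lemma}\label{l:breaks}
The number of pieces of a ray in $X_F$ is bounded by a constant depending only
on $F$.
\end{lemma}

\begin{proof}
For a cell there is one piece. Assume the result for all $F'>F$. By
\eqref{e:mono}, the times at which $w=0$ form an interval, possibly empty or a
point, which contains at most one piece. On each of the at most two remaining
intervals put $y=w/|w|$ and $\varrho=y\cdot\xi$.

The function $\varrho$ is continuous. On a piece of speed $c$ we have
$|\xi_w|=m=(c^{-2}-|\zeta|^2)^{1/2}$ and
\[
d\varrho=(m^2-\varrho^2)^{1/2}\,|dy| .
\]
So $\varrho$ is nondecreasing, and the total distance covered by $y$ on all the
pieces of speed $c$ is at most
\[
\int_{-m}^m(m^2-\varrho^2)^{-1/2}\,d\varrho=\pi .
\]
A piece on which $y$ moves lies in a stratum of dimension at least two. As
$n\le3$, this is a cell or a face, so by Proposition~\ref{p:Mourre} only
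finitely many speeds occur. The length of the curve $y$ is therefore bounded.

Cover the unit sphere of $C_F$ by finitely many open sets over each of which
$X_F$ coincides with some $X_{F'}$, $F'>F$. Using a Lebesgue number of this
cover, we split the ray into a bounded number of rays of these models and apply
the inductive hypothesis.
\end{proof}

\begin{lemma}\label{l:compact}
Let $\gamma_j$ be rays in a bounded part of $X$, defined on intervals
$[a_j,b_j]$ which converge to $[a,b]$, $a<b$. Then a subsequence converges to a
ray $\gamma$, in the sense that $\gamma_j(t_j)\to\gamma(t)$ in $\dT$ whenever
$t_j\to t$.
\end{lemma}

\begin{proof}
The speeds are bounded, so Lemma~\ref{l:breaks} and a covering argument bound
the number of pieces. We may assume that the strata of the pieces are fixed and
that their end points, times and velocities converge. A nondegenerate limit of
pieces in $F'$ lies in $\overline{F'}$ and has its speed in the closed set
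$\cC_{F'}$. It therefore splits into finitely many pieces lying in strata
$F\le F'$, and $\cC_{F'}\subset\cC_F$.

Suppose that the limit curve is in $F$ at time $t$. For large $j$, and on a
fixed interval about $t$, the curves $\gamma_j$ are rays of $X_F$, so
$\pi_F\xi_j$ is constant there. This gives Snell's law for the limit, and also
the convergence of the lifts.
\end{proof}

\section{The radial vector field and propagation along a stratum}
\label{s:radial}

We begin with the abstract velocity estimate. We write $\one(Z\in I)$ for the
spectral projections of a self-adjoint operator $Z$.

\begin{lemma}\label{l:SS}
Let $H$ and $g$ be commuting bounded self-adjoint operators and let $Z$ be
self-adjoint. Suppose that $\ad_Z^kH$ and $\ad_Z^kg$ are bounded for all $k$,
and that for some $\vartheta\in\RR$
\[
g\,i[H,Z]\,g\ge\vartheta g^2 .
\]
Let $\ep>0$, and let $\phi_T$ be a bounded family for which $(1-g)\phi_T$ and
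$\one(Z<-\ep T)\phi_T$ are $O(T^{-\infty})$ as $T\to\infty$. Then
\[
\one\big(Z<(\vartheta-3\ep)T\big)e^{-iTH}\phi_T=O(T^{-\infty}).
\]
\end{lemma}

\begin{proof}
Put $s=\ep T$, $Z_t=(Z-(\vartheta-\ep)t)/s$ and $\phi(t)=e^{-itH}\phi_T$. For
real $\beta\in C_c^\infty(-2,-1)$ let $f(r)=\int_r^\infty\beta^2$, and choose
$\tilde\beta\in C_c^\infty(-2,-1)$ equal to $1$ near $\supp\beta$. All these
functions will be evaluated at $Z_t$.

The commutator expansion expresses $[H,f(Z_t)]$, modulo $O(s^{-N-1})$, as a
linear combination of the operators $s^{-k}f^{(k)}(Z_t)\ad_Z^kH$ with
$1\le k\le N$. Applying it also with $\beta$ and $g$, we find that for every
$N$
\begin{align*}
i[H,f]&=-s^{-1}\beta\,i[H,Z]\,\beta+s^{-2}\tilde\beta\,O(1)\tilde\beta
+O(s^{-N}),\\
[g,\beta]&=s^{-1}O(1)\tilde\beta+O(s^{-N}).
\end{align*}
By the second formula, the hypothesis on $i[H,Z]$ can be applied to
$\beta\phi(t)$ with an error $O(s^{-1})\|\tilde\beta\phi\|^2+O(s^{-\infty})$.
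Hence
\[
\frac d{dt}\langle f\phi,\phi\rangle+\frac\ep s\|\beta\phi\|^2
\le Cs^{-2}\|\tilde\beta\phi\|^2+O(s^{-\infty}).
\]
Since $f(Z_0)\phi_T=O(T^{-\infty})$, integration gives
\[
\langle f(Z_T)\phi(T),\phi(T)\rangle+\frac1T\int_0^T\|\beta\phi\|^2dt
\le\frac C{T^2}\int_0^T\|\tilde\beta\phi\|^2dt+O(T^{-\infty}).
\]
By induction on $m$ the integrals are $O(T^{1-m})$, for every $\beta$ and every
$m$. So the first term is $O(T^{-\infty})$. For $\beta\ne0$ the function $f$ is
a positive constant on $(-\infty,-2]$, and the lemma follows.
\end{proof}

On $X_F$ let $A=\frac12(x\cdot D_x+D_x\cdot x)$ be the generator of dilations.
Then $i[P_F,A]=P_F$, which is the statement that the radial vector field
preserves solutions. The next lemma identifies the symbol of $hA$ with
$x\cdot\eta$. This function is well defined and continuous on the part of the
compressed phase space of $X_F$ where $|\eta|\le1/c_-$.

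\begin{lemma}\label{l:A}
In $X_F$, let $B$ be a test operator at $(x_0,\eta_0)$ and let $\ep>0$. If the
microsupport of $B$ is small enough, then
\[
\one\big(|hA-x_0\cdot\eta_0|>\ep\big)\Psi B^*\equiv0 .
\]
Consequently, if $\phi$ is monochromatic, $I$ is a closed interval and
$\one(hA\notin I)\phi\equiv0$, then $x\cdot\eta\in I$ on $\WF(\phi)$.
\end{lemma}

\begin{proof}
Let $x_0\in F'$, let $z'$ be the variable in $T_{F'}$, and put
$Y=hA-x_0\cdot\eta_0$. Since $x_0\in T_{F'}$,
\[
Y=x_0\cdot(hD_{z'}-\eta_0)+(x-x_0)\cdot hD_x+O(h).
\]
Let $B_1$ be a test operator at $(x_0,\eta_0)$ whose cutoffs have supports of
diameter $r$. Put $R=B_1^*B_1\psi_1(hP)$, where $\psi_1\in C_c^\infty(1/2,2)$
equals $1$ near $1$. The range of $R$ consists of compactly supported functions
which are $H^1$ in each cell, so it lies in the domain of $A$. By
\eqref{e:Korn}, $\|YR\|\le Cr+O(h)$ with $C$ independent of $r$. Fix $r$ so
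that $\|YR\|\le\ep/4$ for small $h$. Then take $B$ with microsupport in the
interior of the set where the cutoffs of $B_1$ equal $1$.

Let $f$ be smooth, equal to $0$ on $[-\ep/2,\ep/2]$ and to $1$ outside
$[-\ep,\ep]$. For any family $u$ put $v=f(Y)\Psi B^*u$. By Fourier inversion,
$1-f(Y)$ is, modulo a negligible operator, an integrable superposition of
dilations by factors $1+O(h^{1/2})$. By \eqref{e:local}, $R$ acts as the
identity on each such dilate of $\Psi B^*u$, up to a uniformly negligible
error. Hence $v\equiv Rv$.

The vector $v'=Y^{-1}v$ is well defined, and $\|v'\|\le2\|v\|/\ep$. Therefore
\[
\|v\|^2=\langle v,Yv'\rangle\equiv\langle YRv,v'\rangle,\qquad
|\langle YRv,v'\rangle|\le\tfrac12\|v\|^2,
\]
so $v$ is negligible.

For the last statement, suppose that $x_0\cdot\eta_0\notin I$. If $B$ has small
microsupport, then $\|B\phi\|^2\equiv\langle\phi,\Psi B^*B\phi\rangle$ is
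negligible, because the two factors have disjoint spectral supports for $hA$,
modulo negligible families.
\end{proof}

\begin{proposition}\label{p:step}
Let $u$ be monochromatic, let $p\in F$, and let $(p,\zeta_0)\in\WF(u)$. Use
coordinates $x=(z,w)$ centered at $p$. For every sufficiently small $\delta>0$
there is a point $(x,\eta)\in\WF(U(-\delta)u)$ such that
\[
|x|\le c_+\delta,\qquad\pi_F\eta=\zeta_0,\qquad x\cdot\eta=-\delta,\qquad
z\cdot\zeta_0\ge-\kappa_F(\zeta_0)\,\delta,
\]
and such that $z$ is parallel to $\zeta_0$ if $\zeta_0\ne0$.
\end{proposition}

\begin{proof}
Fix $\delta$ and $\ep>0$, and write $\kappa=\kappa_F(\zeta_0)$. Let $B$ be a
test operator at $(p,\zeta_0)$ with small microsupport, to be fixed below, and
put $\phi=\Psi B^*Bu$. Then
\[
\langle U(-\delta)u,U(-\delta)\phi\rangle=\langle u,\phi\rangle\equiv\|Bu\|^2
\]
is not negligible. By Lemma~\ref{l:WF}(ii), the wavefront sets of $U(-\delta)u$
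and $U(-\delta)\phi$ intersect. It is enough to show that the stated conditions
hold on $\WF(U(-\delta)\phi)$ up to errors $O(\ep)$, since we may then let
$\ep\to0$ and use compactness. The first two conditions follow from
Lemma~\ref{l:WF}(iii) and (iv).

For the others we may work in $X_F$, by \eqref{e:local}. Rescale by
$x\mapsto x/h$, so that $hP$ and $hD_z$ become $P$ and $D_z$, and put
$T=\delta/h$. We apply Lemma~\ref{l:SS} with $H=-f(L)$, where
$f\in C_c^\infty(\RR)$ and $f(E)=\sqrt E$ near $1$. Multiplying $\phi$ by a
power of $h$, we may assume that it is bounded.

First take $Z=\pm A$ and $g=g_0(L)$, where $g_0$ equals $1$ near $1$ and has
small support. Then $g\,i[H,A]\,g=-Pg^2$, and the iterated commutators are
bounded by homogeneity. Lemma~\ref{l:A} supplies the initial condition if the
microsupport of $B$ is small. We conclude that
\[
\one(|hA+\delta|>4\ep\delta)\,U(-\delta)\phi\equiv0 .
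\]
By Lemma~\ref{l:A} again, $|x\cdot\eta+\delta|\le4\ep\delta$ on
$\WF(U(-\delta)\phi)$.

Now suppose that $\zeta_0\ne0$. Take $Z=z\cdot e$ and $g=g_0(L)g_1(D_z)$, where
$g_1$ equals $1$ near $\zeta_0$ and has small support. Conjugation by $e^{isZ}$
translates $\zeta$, and the forms $Q_\zeta$ are polynomial in $\zeta$ with a
fixed domain. So the iterated commutators are bounded, by the
Helffer--Sj\"ostrand formula. Let $G$ be the operator of the form
$G_\zeta(e;\cdot)$. The resolvent formula for the square root gives, in each
fiber,
\[
g\,i[f(L),Z]\,g=\frac2\pi\int_0^\infty s^{1/2}\,
g\,(L+s)^{-1}G\,(L+s)^{-1}g\,ds .
\]

Let $e=\zeta_0$. If the supports of $g_0$ and $g_1$ are small enough, then
$G\le\kappa+\ep/2$ on the corresponding spectral subspaces. Indeed, otherwise
we would obtain a Weyl sequence contradicting the definition of $\kappa$. Since
\[
\frac2\pi\int_0^\infty s^{1/2}(E+s)^{-2}\,ds=E^{-1/2},
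\]
it follows that $g\,i[H,Z]\,g\ge-(\kappa+\ep)g^2$. If instead $e\perp\zeta_0$,
Lemma~\ref{l:sym}(ii) gives $g\,i[H,\pm Z]\,g\ge-\ep g^2$ in the same way.

The initial conditions of Lemma~\ref{l:SS} hold when the microsupport of $B$ is
small. So $U(-\delta)\phi$ is negligible where
$z\cdot\zeta_0<-(\kappa+4\ep)\delta$, and also where $|z\cdot e|>4\ep\delta$
for $e\perp\zeta_0$. This gives the remaining conditions.
\end{proof}

\section{Diffractive theorem}\label{s:diff}

\begin{proof}[Proof of Theorem~\ref{t:prop}]
We first show, by induction on the codimension of $F$, that each point of
$\WF[u]$ over $F$ is the end point of a short ray contained in $\WF[u]$.
Translate the point to $(0,p,\zeta_0)$, with $p$ the origin. The points
$(x,\eta)$ given by Proposition~\ref{p:step} satisfy
\begin{equation}\label{e:incoming}
w\cdot\eta=-\delta-z\cdot\zeta_0\le-(1-\kappa_F(\zeta_0))\,\delta\le0,
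\end{equation}
where the last inequality is Proposition~\ref{p:Mourre}.

Suppose first that $w=0$ for all small $\delta$, as is necessarily the case
when $F$ is a cell. Then \eqref{e:incoming} forces $\kappa_F(\zeta_0)=1$, so
$|\zeta_0|^{-1}\in\cC_F$. It also forces $z\cdot\zeta_0=-\delta$, so
$z=-\delta\zeta_0/|\zeta_0|^2$. These points trace out a ray in $F$ with
slowness $\zeta_0$, as required.

Otherwise there are $\delta_j\to0$ and points
$(-\delta_j,x_j,\eta_j)\in\WF[u]$, converging to $(0,p,\zeta_0)$, with
$w_j\ne0$ and $w_j\cdot\eta_j\le0$. Choose $\delta_0>0$ so that $X$ coincides
with $X_F$ within distance $3c_+\delta_0$ of $p$. By \eqref{e:mono}, any ray on
$[s,-\delta_j]$, $s\ge-\delta_0$, which ends at $(x_j,\eta_j)$ satisfies
$w\cdot\xi\le0$. Hence $|w|\ge|w_j|$ along it, and it lies entirely in strata
$F'>F$.

Consider the set of $s\in[-\delta_0,-\delta_j]$ for which such a ray exists in
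$\WF[u]$. It is an interval containing $-\delta_j$. It is open by the inductive
hypothesis, because two rays whose lifts agree at a common end point join to
form a ray. It is closed by Lemma~\ref{l:compact} and the closedness of
$\WF[u]$. So it contains $-\delta_0$. Letting $j\to\infty$ and using
Lemma~\ref{l:compact} once more, we obtain a ray in $\WF[u]$ on $[-\delta_0,0]$
which ends at $(p,\zeta_0)$. This completes the induction.

The same connectedness argument now extends the ray backward over any bounded
interval, and hence for all negative times. Complex conjugation reverses $t$
and $\zeta$, and so gives the forward extension.
\end{proof}

\section{Scattering matrix}\label{s:S}

From now on we work in $X_F$, with $d\ge2$, and drop the subscript $F$ from the
operators.

Consider a ray with incoming slowness $\xi'$ and outgoing slowness $\xi$, equal
to $a'+tv'$ for $t\ll0$ and to $a+tv$ for $t\gg0$. After translations in $t$
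and $z$ we may assume that
\begin{equation}\label{e:normal}
\pi_Fa'=0,\qquad a'\cdot\xi'=0 .
\end{equation}
Then $a\cdot\xi=0$ by \eqref{e:mono}, and the ray is a Keller ray exactly when
$a=a'=0$.

\begin{lemma}\label{l:null}
The set $\cG$ is closed and has measure zero.
\end{lemma}

\begin{proof}
Let geometric pairs converge in $\cD$. Normalize the corresponding rays by
\eqref{e:normal}, and dilate them so that $|a|+|a'|=1$. There is then a fixed
$T_0$ such that the two half-lines lie inside $K'$ and $K$ for $t\le-T_0$ and
$t\ge T_0$ respectively. Rays do not break inside cells, so they coincide with
the half-lines at these times. Lemma~\ref{l:compact} gives a limit ray, which
again has $|a|+|a'|=1$. Thus $\cG$ is closed.

Rays with no break have $\xi=\xi'$, and such pairs form a null set. For the
other rays, fix the number of pieces, their speeds, and the strata containing
the pieces and the breaks. There are countably many such choices. For each of
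them, the break points $x_1,\dots,x_m$, the break times $t_1,\dots,t_m$ and the
slownesses $\xi'=\xi_0,\xi_1,\dots,\xi_m=\xi$ range over a semialgebraic set.
This set is a finite union of smooth manifolds.

On each of these manifolds $x_j\cdot(d\xi_j-d\xi_{j-1})=0$, because $x_j$ lies
in the linear span of its stratum and $\xi_j-\xi_{j-1}$ is orthogonal to that
span. Also $(x_{j+1}-x_j)\cdot d\xi_j=0$, because $x_{j+1}-x_j$ is parallel to
$\xi_j$ and $|\xi_j|$ is fixed. Summing these relations gives
\begin{equation}\label{e:Fermat}
x_1\cdot d\xi'=x_m\cdot d\xi .
\end{equation}

Suppose that the map from the manifold to $\cD$ is a submersion at some point.
Varying $\theta'$ alone in \eqref{e:Fermat} shows that the normal component of
$x_1$ is parallel to $\xi'_w$. The incoming half-line then stays in $K'$ until
it meets $F$, so $x_1\in F$. In the same way $x_m\in F$. Varying $\sigma$ gives
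$x_1=x_m$, and \eqref{e:mono} gives $t_1=t_m$. The ray is thus a Keller ray.
Every other ray is a critical point, and Sard's theorem completes the proof.
\end{proof}

Let $P_K$ and $U_K(t)$ be the operators for all of $\RR^n$ filled with the
material of $K$. Let $\mathcal H_+$ be the space of $L^2$ functions of
polarization $\Pi$ whose Fourier transforms vanish outside the open cone of
outgoing covectors. On this space $P_K=c|D|$.

Suppose that $g\in\mathcal H_+$ and that $\hat g$ is smooth and compactly
supported in that cone. By nonstationary phase, $U_K(t)g$ is $O(t^{-\infty})$
outside the set $\{\operatorname{dist}(x,\RR^n\setminus K)\ge\ep t\}$, for some
$\ep>0$. For $m\in C_c^\infty(0,\infty)$, \eqref{e:cos} and finite propagation
speed then give
\[
m(P)\one_KU_K(t)g=\one_KU_K(t)m(P_K)g+O(t^{-\infty}).
\]
Choose $m$ equal to $1$ on the spectral support of $g$, and apply this formula
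with $m(r)$ and with $rm(r)$. It follows that the derivative of
$U(-t)m(P)\one_KU_K(t)g$ is $O(t^{-\infty})$. Hence the limit
\[
W_+g=\lim_{t\to\infty}U(-t)\one_KU_K(t)g
\]
exists, and $W_+$ extends to an isometry on $\mathcal H_+$. It intertwines
$P_K$ with $P$, and it commutes with dilations and with translations in $z$.

The same proof, with $m(hP)$ in place of $m(P)$, gives a uniform version. Let
$g_h\in\mathcal H_+$ have frequencies comparable to $1/h$. Suppose that for
$t\ge0$ the function $U_K(t)g_h$ is $O((h/(1+t))^\infty)$ outside
$\{\operatorname{dist}(x,\RR^n\setminus K)\ge\ep(1+t)\}$. Then
\begin{equation}\label{e:W}
W_+g_h\equiv\one_Kg_h .
\end{equation}
We define $\mathcal H_-$ and $W_-$ in the same way, using the incoming channel
and $t\to-\infty$.

Write frequencies as $\tau\xi$ and $\tau\xi'$, with $\tau>0$. Lebesgue measure
becomes $\tau^{n-1}d\tau\,d\nu(\xi)$, for a smooth positive density $d\nu$. The
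contraction $\mathcal S=W_+^*W_-$ commutes with functions of $(\tau,\sigma)$,
so it acts fiberwise in these variables. It also commutes with dilations, so
its fibers do not depend on $\tau$. Therefore
\begin{equation}\label{e:S}
\widehat{\mathcal Sf}(\tau\xi)
=\int S(\sigma,\theta,\theta')\hat f(\tau\xi')\,d\theta',\qquad
\pi_F\xi'=\pi_F\xi=\sigma,
\end{equation}
for a distribution $S$ on $\cD$. This is the diffraction coefficient.

\begin{proof}[Proof of Theorem~\ref{t:S}]
In view of Lemma~\ref{l:null}, it remains to prove smoothness near a pair
$(\xi_0,\xi_0')\notin\cG$. Let $b(\xi)$ and $b'(\xi')$ be smooth polarization
vectors, supported so near $\xi_0$ and $\xi_0'$ that no geometric pair lies in
the product of their supports. Using local coordinates for $\theta$ and
$\theta'$, put
\[
\varphi(\xi)=\alpha\cdot\sigma+\beta\cdot\theta,\qquad
\varphi'(\xi')=\beta'\cdot\theta',\qquad|(\alpha,\beta,\beta')|=1 .
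\]
With $0\ne\psi\in C_c^\infty(\RR)$ real, define
\begin{align*}
\hat g(\tau\xi)&=\psi\big(h^{-1/2}(h\tau-1)\big)\,b(\xi)\,
e^{-i\varphi(\xi)/h},\\
\hat f(\tau\xi')&=\psi\big(h^{-1/2}(h\tau-1)\big)\,b'(\xi')\,
e^{-i\varphi'(\xi')/h}.
\end{align*}
By \eqref{e:S}, $\langle\mathcal Sf,g\rangle$ is the Fourier transform of the
localized distribution $\langle Sb',b\rangle\,d\nu\,d\theta'$ at the point
$(-\alpha,-\beta,\beta')/h$, multiplied by a factor comparable to a power of
$h$. We must show that it is $O(h^\infty)$, uniformly in
$(\alpha,\beta,\beta')$. If it is not, then it fails to be negligible along
some sequence $h\to0$ on which these parameters converge.

Extend $\varphi$ and $\varphi'$ to be homogeneous of degree zero, and let
$a(\xi)$ and $a'(\xi')$ be their gradients for the limiting parameters. By
nonstationary phase, $U_K(t)g$ is concentrated on the points
$(a(\xi)+tv,\xi)$ with $\xi\in\supp b$, and similarly for $f$. For a large
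fixed $T_0$, \eqref{e:W} therefore applies to $U_K(T_0)g$, and its incoming
analogue applies to $U_{K'}(-T_0)f$. The families
\[
g_+=\one_KU_K(T_0)g,\qquad f_-=\one_{K'}U_{K'}(-T_0)f
\]
are thus monochromatic and negligible outside a compact set, and
\[
\langle\mathcal Sf,g\rangle\equiv\langle U(2T_0)f_-,g_+\rangle .
\]

By Lemma~\ref{l:WF}(ii) and Theorem~\ref{t:prop}, some ray on $[-T_0,T_0]$
joins a point $(a'(\xi')-T_0v',\xi')$ to a point $(a(\xi)+T_0v,\xi)$, with
$\xi\in\supp b$ and $\xi'\in\supp b'$. Extend it by the two half-lines. Since
$\varphi'$ depends only on the direction of $\xi'_w$, the vector $a'$ satisfies
\eqref{e:normal}. Since $(\alpha,\beta,\beta')\ne0$, the vectors $a$ and $a'$
are not both zero. So this is not a Keller ray, and $(\xi,\xi')\in\cG$,
contrary to the choice of supports.
\end{proof}

\section{Conormality of the diffracted wave}\label{s:conormal}

\begin{proof}[Proof of Theorem~\ref{t:con}]
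Put $B_0=\varphi\,\chi(D)\Pi(D)$ and $B_0'=\chi'(D)\Pi'(D)\varphi'$. Free rays
which leave $\supp\varphi$ with directions in $\supp\chi$ remain in $K$, at a
distance at least $\ep(1+t)$ from its boundary. So \eqref{e:W} applies to the
dyadic frequency pieces of $B_0^*$. Moreover, on these pieces $\one_K$ may be
replaced by $\varphi_1$.

The piece of $W_+B_0^*-B^*$ at frequency $1/h$ is therefore $O(h^\infty)$ on
$L^2$. It remains polynomially bounded after any power of $L$ is applied, so by
interpolation it is $O(h^\infty)$ as a map into the domain of each such power.
The low frequency piece also maps into these domains. Thus $W_+B_0^*-B^*$ maps
every Sobolev space into the domains of all powers of $L$. The same holds for
$W_-B_0'-B'$. Modulo a kernel smooth in $(t,x,x')$, it follows that
\[
BU(t)B'=B_0W_+^*U(t)W_-B_0'=B_0U_K(t)\mathcal SB_0' .
\]

By \eqref{e:S}, the kernel on the right is, near $(x_0,x_0')$,
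\[
(2\pi)^{-n}\int e^{i\tau(\Phi-t)}\chi(\tau\xi)\,S(\sigma,\theta,\theta')\,
\chi'(\tau\xi')\,\tau^{n-1}\,d\tau\,d\nu(\xi)\,d\theta' .
\]
Here, with $m=(c^{-2}-|\sigma|^2)^{1/2}$ and $m'=(c'^{-2}-|\sigma|^2)^{1/2}$,
\[
\Phi=x\cdot\xi-x'\cdot\xi'
=(z-z')\cdot\sigma+m\,w\cdot\theta-m'\,w'\cdot\theta' .
\]
By Theorem~\ref{t:S}, $S$ is smooth on the support of the cutoffs if their
cones are narrow enough.

On that support $\Phi$ is stationary in $\theta$ and $\theta'$ only at
$\theta=w/|w|$ and $\theta'=-w'/|w'|$, where it has a nondegenerate maximum.
The remaining function
\[
(z-z')\cdot\sigma+m|w|+m'|w'|
\]
has negative definite Hessian in $\sigma$. Its critical point is the value of
$\sigma$ for which the two half-lines through $x'$ and $x$ meet on $F$. The
critical value is the travel time along this Keller ray. By Snell's law and
convexity, this time is $T(x,x')$.

We may therefore apply stationary phase in the
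$(n-d)+2(d-1)=n+d-2$ variables $(\sigma,\theta,\theta')$. It gives a classical
symbol of order
\[
n-1-\frac{n+d-2}2=\frac{n-d}2,
\]
whose leading coefficient is a nonzero scalar multiple of the value of $S$ at
the critical point.
\end{proof}

\end{document}
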